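# Second order Sobolev type inequalities and Talenti's gradient estimate beyond the exponent two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $-\Delta u=f$ and $-\Delta v=f^\sharp$ in $\mathbb R^n$, where $f^\sharp$ is the symmetric decreasing rearrangement of $f$. Talenti's comparison theorem of 1976 gives $\|\nabla u\|_q\le\|\nabla v\|_q$ for $q\le2$. We prove that this inequality remains true for $2<q\le q_0$, where $q_0>2$ is independent of the dimension, and we find all cases of equality. The inequality fails for $q\ge 3+\frac1{n-1}$. In the new range of exponents we obtain the sharp constant and all extremals of the second order Sobolev inequality for the gradient. We also obtain a symmetrization principle for derivatives of every order.

*Mathematics Subject Classification:* 26D10, 46E35, 35B51.

*Key words:* Talenti comparison principle, Pólya–Szegő inequality, second order Sobolev inequality, sharp constants.

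## 1. Introduction

Let $n\ge2$, and let $\omega_n$ be the volume of the unit ball of $\mathbb R^n$. Scalar functions are real valued. We write $f^*$ for the decreasing rearrangement of $|f|$, and
$$f^{**}(t)=\frac1t\int_0^tf^*,\qquad f^\sharp(x)=f^*(\omega_n|x|^n).$$
For $1<r<n$, let $D^{1,r}$ be the space of $\varphi\in L^{nr/(n-r)}(\mathbb R^n)$ with $\nabla\varphi\in L^r$. Sharp first order inequalities are reduced to radial functions by the Pólya–Szegő inequality
$$\|\nabla\varphi^\sharp\|_r\le\|\nabla\varphi\|_r. \tag{1.1}$$

Rearrangement does not preserve second order Sobolev spaces, so at second order one rearranges the Laplacian instead. Given $1<p<n$, $q=\frac{np}{n-p}$ and $f\in L^p(\mathbb R^n)$, let $u,v$ be the solutions, unique up to constants, of
$$-\Delta u=f,\qquad-\Delta v=f^\sharp,\qquad \nabla u,\nabla v\in L^q(\mathbb R^n). \tag{1.2}$$
Then
$$|\nabla v(x)|=\frac{|x|}{n}\,f^{**}(\omega_n|x|^n). \tag{1.3}$$
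Talenti [15] proved that $u^\sharp\le v$ when the solutions vanish at infinity. This comparison is the standard substitute for (1.1). For example, Nguyen [13] uses its version in the hyperbolic space to reduce to radial functions the inequality
$$\int_{\mathbb H^n}(\Delta_gu)^2\,dV_g-\frac{(n-1)^4}{16}\int_{\mathbb H^n}u^2\,dV_g\ge S_2(n,2)\|u\|^2_{2n/(n-4)},\qquad n\ge5,$$
where $S_2(n,2)$ is the sharp Euclidean constant. Such arguments control $u$, but not the intermediate derivative $\nabla u$. For the gradient, Talenti [15] proved
$$\int_{\mathbb R^n}|\nabla u|^q\,dx\le\int_{\mathbb R^n}|\nabla v|^q\,dx \tag{1.4}$$
under the restriction $q\le2$. This covers only $p\le\frac{2n}{n+2}$, and no admissible $p$ in the plane.

The exponent $2$ is the limit of Talenti's method. His proof applies to all divergence form operators with bounded measurable coefficients. For such operators, Meyers' examples [12] show that, for any given $q>2$, the gradient need not lie in $L^q_{\rm loc}$. For the Laplacian, the case $q=\infty$ was studied by Cianchi [5], and symmetric data are not optimal there. A different second order symmetrization, due to Ignat, Nahon and Nguyen [7], uses quadratic means of $|\nabla u|$ over spheres and is again tied to the exponent $2$. To our knowledge, (1.4) was not known for any $q>2$ in any dimension.

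Our first main result is that (1.4) holds beyond $2$, uniformly in the dimension.

**Theorem 1.1.** *There is an absolute constant $q_0>2$ with the following property. Let $n\ge2$, $2<q\le q_0$, $\frac1p=\frac1q+\frac1n$ and $f\in L^p(\mathbb R^n)$. Then the solutions of (1.2) satisfy (1.4). Equality holds if and only if $f$ or $-f$ is a translate of $f^\sharp$.*

*If $q\ge3+\frac1{n-1}$, then (1.4) fails for some bounded, compactly supported $f\ge0$.*

Thus the threshold for (1.4) lies between $q_0$ and $4$ in every dimension. The constant $q_0-2$ produced by our proof is small, and we do not determine the exact threshold.

The second result is the sharp form of the second order Sobolev inequality for the gradient.

**Theorem 1.2.** *Let $1<p<n$, and suppose that $q=\frac{np}{n-p}\in(2,q_0]$. If $\nabla u\in L^q(\mathbb R^n)$ and $\Delta u\in L^p(\mathbb R^n)$, then*
$$\|\nabla u\|_q\le\frac1n\left(\frac{n-p}{n(p-1)}\right)^{\frac1p}\left(\frac{p\,\Gamma(n)}{(n-p)\,\omega_n\Gamma(\frac np)\Gamma(n-\frac np)}\right)^{\frac1n}\|\Delta u\|_p. \tag{1.5}$$
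*Equality holds if and only if*
$$\nabla u(x)=\frac{c\,(x-x_0)}{(\lambda+|x-x_0|^q)^{n/q}}$$
*for some $c\in\mathbb R$, $\lambda>0$ and $x_0\in\mathbb R^n$.*

For derivatives of higher order, put $\nabla^m=\Delta^{m/2}$ if $m$ is even and $\nabla^m=\nabla\Delta^{(m-1)/2}$ if $m$ is odd. For $1<p<\frac n{m-1}$, let $D^{m,p}$ be the completion of $C_0^\infty(\mathbb R^n)$ in the norm $\|\nabla^mu\|_p$, with its elements taken modulo constants. The concentration-compactness method of Lions [11] produces extremals for the Sobolev inequalities on these spaces, but does not decide whether they are symmetric.

**Theorem 1.3.** *Let $m\ge2$ and $1<p<\frac n{m-1}$, and suppose that $q=\frac{np}{n-(m-1)p}\in(2,q_0]$. For every $u\in D^{m,p}$ there is a radial $v\in D^{m,p}$ such that*
$$\|\nabla^mv\|_p\le\|\nabla^mu\|_p,\qquad\|\nabla v\|_q\ge\|\nabla u\|_q.$$
*The second inequality is strict unless $u$ is radial about some point. In particular, the best constant in $\|\nabla u\|_q\le C\|\nabla^mu\|_p$ is the radial one, and every extremal is radial about some point.*

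It matters here that $q_0$ does not depend on $n$. For fixed $m$ and fixed $p<q_0$, the condition $q\le q_0$ holds in all large dimensions.

All three theorems follow from a strengthening of (1.1), in which an arbitrary divergence free field may be added to $\nabla\varphi$.

**Theorem 1.4.** *There is an absolute constant $\varepsilon_0\in(0,\frac1{10}]$ with the following property. Let $n\ge2$ and $2-\varepsilon_0\le r<2$. Let $b\in L^r(\mathbb R^n)$ be positive and radial, with*
$$\Big|\log\frac{b(x)}{b(y)}\Big|\le2n\,\Big|\log\frac{|x|}{|y|}\Big|. \tag{1.6}$$
*For $\varphi\in D^{1,r}$ put*
$$\mathcal P=r\int b^{r-1}|\nabla\varphi^\sharp|\,dx-(r-1)\int b^r\,dx,\qquad\mathcal D=\int|\nabla\varphi|^r\,dx-\mathcal P.$$
*Then every $Y\in L^r(\mathbb R^n;\mathbb R^n)$ with $\operatorname{div}Y=\Delta\varphi$ satisfies*
$$\int|Y|^r\,dx\ge\mathcal P+\tfrac12\mathcal D. \tag{1.7}$$

By (1.1) and Young's inequality, the deficit $\mathcal D$ is nonnegative.

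Let us describe the proof. Write $r=2-\varepsilon$. Iwaniec and Sbordone [8] showed that $|\nabla\varphi|^{-\varepsilon}\nabla\varphi$ is a gradient up to an error of relative size $O(\varepsilon)$. This alone gives (1.4) only with a constant $1+O(\varepsilon)$. We show that the loss is at most $O(\varepsilon)$ times the *deficit*, using the fact that $\eta(\varphi)\nabla\varphi$ is a gradient for every $\eta$. The price is a weight which depends on $\varphi$ and need not be a Muckenhoupt weight. The Gaussian isoperimetric inequality shows that large oscillations of this weight are paid for by the deficit.

To keep all constants independent of $n$, we use space-time Brownian motion, as in Bañuelos and Méndez-Hernández [1]. We also use stopping times of the kind found in the sparse domination arguments of Lacey [9] and of Domelevo and Petermichl [6].

Section 2 collects facts on rearrangements and proves a maximal inequality. Theorem 1.4 is proved in Section 3, and Theorems 1.1–1.3 in Section 4.

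## 2. Preliminaries

The letters $C,c$ denote positive absolute constants, unless stated otherwise.

We use the Hardy–Littlewood inequality $\int fg\le\int f^\sharp g^\sharp$. If $g=g^\sharp$ is positive and strictly decreasing, equality forces $f=f^\sharp$. For this and for the Riesz rearrangement inequality, see [10, Chapter 3].

If $\varphi\in D^{1,r}$, then $\varphi^*$ is locally absolutely continuous. By the theorem of Brothers and Ziemer [4], if equality holds in (1.1) and $\nabla\varphi^\sharp\ne0$ a.e., then $\varphi$ or $-\varphi$ is a translate of $\varphi^\sharp$.

By a *Gaussian of variance $\sigma$* we mean a normal distribution $\gamma$ on $\mathbb R^n$ with covariance $\sigma I$. We write $\langle g\rangle_\gamma=\int g\,d\gamma$. Let $\Phi$ be the standard normal distribution function and $\mathcal I=\Phi'\circ\Phi^{-1}$. The Gaussian isoperimetric inequality [3, 14] states that
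$$\operatorname{Per}_\gamma(E)\ge\sigma^{-1/2}\,\mathcal I(\gamma(E)), \tag{2.1}$$
where $\operatorname{Per}_\gamma$ is the perimeter weighted by the density of $\gamma$. We shall use that $\mathcal I(a)\ge\frac12\min(a,1-a)$, and that
$$\int_a^{1-a}\frac{dy}{\mathcal I(y)}=2\Phi^{-1}(1-a)\le2\sqrt{2\log(1/a)},\qquad0<a<\tfrac12. \tag{2.2}$$

Let $P_\sigma=e^{\sigma\Delta/2}$. Fix $T>0$, and let $(x_t)_{0\le t\le T}$ be Brownian motion with filtration $(\mathcal F_t)$. The symbol $\mathbb E$ denotes expectation followed by integration in $x_0$ with respect to Lebesgue measure. Thus $\mathbb E\,g(x_t)=\int g\,dx$ for every $t$. Martingale inequalities are applied for each starting point and then integrated.

Let $\gamma_t$ be the Gaussian with center $x_t$ and variance $T-t$. Then
$$\langle g\rangle_{\gamma_t}=P_{T-t}g(x_t)=\mathbb E[g(x_T)\mid\mathcal F_t].$$

**Lemma 2.1.** *If $g\in L^2$ vanishes outside a set of measure $\omega_na^n$, then*
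$$\|P_\sigma g\|_2\le(1+n\sigma/a^2)^{-n/8}\|g\|_2.$$

*Proof.* We have $\|P_\sigma g\|_2^2=\int gP_{2\sigma}g$. By the Riesz inequality, we may assume that $g$ is supported in $\{|x|\le a\}$. Put $\psi(x)=e^{-n|x|^2/(4a^2)}$ and $y=n\sigma/a^2$. For $|x|\le a$,
$$\frac{P_{2\sigma}\psi(x)}{\psi(x)}=(1+y)^{-n/2}\exp\Big(\frac{n|x|^2}{4a^2}\,\frac y{1+y}\Big)\le(1+y)^{-n/4},$$
because $\frac y{1+y}\le\log(1+y)$. The Schur test gives the claim. ∎

This decay allows us to insert a growing factor into Doob's inequality. From now on $\kappa=\frac1{100}$.

**Lemma 2.2.** *Let $\rho$ be a measurable function with $0<\rho<\infty$ a.e. and $|\{\rho\le a\}|=\omega_na^n$ for all $a>0$. Put*
$$\Lambda_\sigma(x)=\big(1+n\sigma/\rho(x)^2\big)^n.$$
*Then, for every $g\ge0$,*
$$\mathbb E\sup_{t<T}\big\langle\Lambda_{T-t}^\kappa\,g\big\rangle_{\gamma_t}^2\le C\int g^2\,dx.$$

*Proof.* For $j\in\mathbb Z$ put
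$$g_j=g\,1_{\{2^{j-1}<\rho\le2^j\}},\qquad\ell_j(\sigma)=(1+n\sigma4^{-j})^n.$$
Where $g_j\ne0$ we have $\Lambda_\sigma\le\ell_j(\sigma)^4$. For integers $m\ge0$, let $\sigma_{j,m}=4^j(e^{m/n}-1)/n$, so that $\ell_j(\sigma_{j,m})=e^m$. Define
$$A_m=\sum_{j:\ \sigma_{j,m}\le T}P_{\sigma_{j,m}}g_j\,(x_{T-\sigma_{j,m}}).$$
If $T-t\ge\sigma_{j,m}$, the conditional expectation of the $j$-th term given $\mathcal F_t$ is $P_{T-t}g_j(x_t)$. Therefore
$$\big\langle\Lambda_{T-t}^\kappa g\big\rangle_{\gamma_t}\le\sum_{m\ge0}e^{4\kappa(m+1)}\,\mathbb E[A_m\mid\mathcal F_t]. \tag{2.3}$$

We have $A_0=g(x_T)$. For $m\ge1$ and $j\le k$,
$$\ell_j(\sigma_{k,m})\ge(1+4^{k-j}/n)^n\ge4^{k-j}.$$
The Markov property and Lemma 2.1 then give
$$\mathbb EA_m^2\le2\sum_{j\le k}\int P_{\sigma_{k,m}}g_j\,P_{\sigma_{k,m}}g_k\,dx\le2e^{-m/8}\sum_{j\le k}4^{-(k-j)/8}\|g_j\|_2\|g_k\|_2\le Ce^{-m/8}\|g\|_2^2.$$
Since $4\kappa<\frac1{16}$, the lemma follows from (2.3) and the inequalities of Doob and Minkowski. ∎

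## 3. Proof of Theorem 1.4

Let $r=2-\varepsilon$ with $0<\varepsilon\le\frac1{10}$, and let $q=\frac r{r-1}$. The case $\varphi=0$ is trivial, so assume $\varphi\ne0$.

We first replace $(\varphi,Y)$ by $(P_\delta\varphi,P_\delta Y)$. This is permitted because all terms of (1.7) converge as $\delta\to0$. Only $\mathcal P$ needs comment. The functions $(P_\delta\varphi)^\sharp$ converge to $\varphi^\sharp$ in $L^{nr/(n-r)}$ and are bounded in $D^{1,r}$, so their gradients converge weakly in $L^r$. Moreover, $|\nabla\varphi^\sharp|=-\frac x{|x|}\cdot\nabla\varphi^\sharp$ is linear in the gradient, and $b^{r-1}\in L^q$.

We may thus assume that $\varphi$ is real analytic, nonconstant and tends to zero at infinity, and that $\nabla\varphi$ and $Y$ are smooth and bounded. Put
$$X=\nabla\varphi,\qquad W=|X|,\qquad Z=Y-X,$$
so that $\operatorname{div}Z=0$.

The level sets of $\varphi$ have measure zero. Hence the function
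$$s(x)=\log\big|\{|\varphi|>|\varphi(x)|\}\big|$$
is finite a.e., and $|\{x:s(x)<s\}|=e^s$ for all $s\in\mathbb R$. Let $R(s)=(e^s/\omega_n)^{1/n}$. Write $b(s)$ and $w(s)$ for the values of $b$ and $|\nabla\varphi^\sharp|$ on the sphere of radius $R(s)$. By (1.6), $\log b(s)$ is $2$-Lipschitz. Put
$$\beta(x)=b(s(x)),\qquad\rho(x)=R(s(x)).$$
Then $\beta$ is equimeasurable with $b$, and $\rho$ satisfies the hypothesis of Lemma 2.2.

Let $\mu$ be Lebesgue measure or a Gaussian. For Borel $\eta\ge0$, the coarea formula reads
$$\int\eta(s(x))\,W\,d\mu=\int_{\mathbb R}\eta(s)\operatorname{Per}_\mu(\{x:s(x)<s\})\,w(s)\,\frac{R(s)}n\,ds. \tag{3.1}$$

We now define a density which collects all the deficits. Let $\Theta=\{s:w(s)<b(s)/2\}$, and set $h=h_1+h_2+h_3$, where
$$h_1=\frac{(W-\beta)^2}{(W+\beta)^\varepsilon},\qquad h_2=\frac{|Z|^2}{(W+|Z|)^\varepsilon},\qquad h_3(x)=\int_{\Theta\cap(s(x),\infty)}b(s)^r\,ds.$$
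Finally, for $\lambda>0$, put
$$U=W\,1_{\{W>2\beta\}},\qquad G=\max(W/2,\beta)^{-\varepsilon}X,\qquad X_\lambda=\max(\lambda,\beta)^{-\varepsilon}X.$$
We have $G\in L^q$, because $|G|\le2W^{r-1}$. Since $\beta$ is a Borel function of $\varphi$, each $X_\lambda$ is the gradient of a Lipschitz function of $\varphi$.

**Lemma 3.1.** *We have*
$$\int|Y|^r\ge\int W^r+r\int W^{-\varepsilon}X\cdot Z+c\int h_2, \tag{3.2}$$
$$\int(h_1+h_3)\le C\mathcal D. \tag{3.3}$$
*Moreover, almost everywhere,*
$$U^r\le Ch,\qquad|Z|\le C\big(h^{1/r}+\beta^{\varepsilon/2}h^{1/2}\big), \tag{3.4}$$
$$|W^{-\varepsilon}X-G|\,|Z|\le C\varepsilon h, \tag{3.5}$$
$$|G-X_\lambda|\le C\varepsilon\big(\lambda^{1-\varepsilon}+\lambda^{-\frac14-\varepsilon}U^{5/4}\big). \tag{3.6}$$

*Proof.* The Hessian of $|\xi|^r$ is at least $r(r-1)|\xi|^{-\varepsilon}I$. Hence
$$|\xi+\zeta|^r\ge|\xi|^r+r|\xi|^{-\varepsilon}\xi\cdot\zeta+c\,(|\xi|+|\zeta|)^{-\varepsilon}|\zeta|^2, \tag{3.7}$$
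which gives (3.2).

By (3.1) and the Euclidean isoperimetric inequality, $\int\beta^{r-1}W\ge\int b^{r-1}|\nabla\varphi^\sharp|$. Together with (3.7), this yields
$$\mathcal D\ge\int\big(W^r-r\beta^{r-1}W+(r-1)\beta^r\big)\,dx\ge c\int h_1.$$
Using (1.1) instead, we get
$$\mathcal D\ge\int_{\mathbb R}\big(w^r-rb^{r-1}w+(r-1)b^r\big)e^s\,ds\ge c\int_\Theta b^re^s\,ds=c\int h_3\,dx.$$
This proves (3.3).

The first bound in (3.4) follows from the definition of $h_1$. For the second, start from $|Z|^2\le h\,(2\beta+U+|Z|)^\varepsilon$. If $\beta$ is the largest of $\beta$, $U$ and $|Z|$, we get $|Z|\le C\beta^{\varepsilon/2}h^{1/2}$. Otherwise we get $|Z|\le Ch^{1/r}$.

For $0\le y\le2$ we have $|y^{1-\varepsilon}-y|\le C\varepsilon|1-y|$. Treating the cases $W\le2\beta$ and $W>2\beta$ separately, we find
$$|W^{-\varepsilon}X-G|\le C\varepsilon\,|W-\beta|\,(W+\beta)^{-\varepsilon}.$$
Multiply by $|Z|$. If $|Z|\le W+\beta$, the right side becomes at most $C\varepsilon(h_1h_2)^{1/2}$. Otherwise it is at most $C\varepsilon|Z|^r\le C\varepsilon h_2$. This proves (3.5).

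For (3.6), put $a=\max(W/2,\beta)$ and $a'=\max(\lambda,\beta)$. If $a<a'$, then $a'=\lambda$ and $W\le2a$, so
$$|G-X_\lambda|\le2a(a^{-\varepsilon}-\lambda^{-\varepsilon})\le C\varepsilon\lambda^{1-\varepsilon}.$$
If $a>a'$, then $W=U>\lambda$, so
$$|G-X_\lambda|\le U(\lambda^{-\varepsilon}-U^{-\varepsilon})\le\varepsilon\lambda^{-\varepsilon}U\log\frac U\lambda\le4\varepsilon\lambda^{-\frac14-\varepsilon}U^{5/4}.\qquad∎$$

It remains to estimate $\int G\cdot Z$. For a Gaussian $\gamma$, put
$$Q(\gamma)=\langle U^{5/4}\rangle_\gamma^{\frac45(1-\varepsilon)}\,\langle|Z|\rangle_\gamma.$$

**Lemma 3.2.** *We have*
$$\Big|\int G\cdot Z\,dx\Big|\le C\varepsilon\,\sup_{T>0}\ \mathbb E\sup_{t<T}Q(\gamma_t).$$

*Proof.* Let $\operatorname{curl}G$ be the matrix $(\partial_jG_i-\partial_iG_j)$. We use Hilbert–Schmidt norms, so $|\operatorname{curl}G|\le2|\nabla G|$. Since $\operatorname{div}Z=0$, integration by parts gives
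$$-\frac d{d\sigma}\int P_\sigma G\cdot P_\sigma Z=\int\nabla P_\sigma G:\nabla P_\sigma Z=\int\operatorname{curl}P_\sigma G:\nabla P_\sigma Z.$$
As $T\to\infty$, $P_TG\to0$ in $L^q$. It is therefore enough to bound
$$\mathbb E\int_0^T|\operatorname{curl}P_{T-t}G|(x_t)\,|\nabla P_{T-t}Z|(x_t)\,dt. \tag{3.8}$$
This vanishes if $Z=0$. It also vanishes if $U=0$ a.e., since (3.6) with $\lambda\to0$ then shows that $\operatorname{curl}G=0$.

In the remaining case,
$$\mathfrak u_t=\langle U^{5/4}\rangle_{\gamma_t},\qquad\mathfrak z_t=\langle|Z|\rangle_{\gamma_t}$$
are positive, bounded, continuous martingales on $[0,T)$. Let $\tau_0=0$. Let $\tau_{k+1}$ be the first time $t\in(\tau_k,T)$ at which $\mathfrak u_t=4\mathfrak u_{\tau_k}$ or $\mathfrak z_t=4\mathfrak z_{\tau_k}$, with $\tau_{k+1}=T$ if there is no such time. The maximal inequality for positive martingales gives
$$\mathbb P(\tau_{k+1}=T\mid\mathcal F_{\tau_k})\ge\tfrac12\qquad\text{on }\{\tau_k<T\}. \tag{3.9}$$
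In particular, almost surely $\tau_k=T$ for large $k$.

Condition on $\mathcal F_{\tau_k}$, and choose $\lambda\in2^{\mathbb Z}$ with $\lambda\le\mathfrak u_{\tau_k}^{4/5}<2\lambda$. For $\tau_k\le t<\tau_{k+1}$, the definition of $\tau_{k+1}$ and (3.6) give
$$|P_{T-t}(G-X_\lambda)(x_t)|\le C\varepsilon\,\mathfrak u_{\tau_k}^{\frac45(1-\varepsilon)},\qquad|P_{T-t}Z(x_t)|\le4\mathfrak z_{\tau_k}.$$
Apply the Itô isometry to these two vector martingales. Since $\operatorname{curl}X_\lambda=0$, the Cauchy–Schwarz inequality gives
$$\mathbb E\Big[\int_{\tau_k}^{\tau_{k+1}}|\operatorname{curl}P_{T-t}G|\,|\nabla P_{T-t}Z|\,(x_t)\,dt\ \Big|\ \mathcal F_{\tau_k}\Big]\le C\varepsilon\,Q(\gamma_{\tau_k}).$$
Now sum over $k$ and use (3.9). The events $\{\tau_k<T=\tau_{k+1}\}$ are disjoint, so (3.8) is at most
$$2C\varepsilon\sum_k\mathbb E\big[1_{\{\tau_k<T=\tau_{k+1}\}}Q(\gamma_{\tau_k})\big]\le2C\varepsilon\,\mathbb E\sup_{t<T}Q(\gamma_t).\qquad∎$$

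The next lemma is the main step. By (3.4), $h$ controls $Z$ only weakly where $\beta$ is large. We must show that this region does not interact with the part of $U$ where $\beta$ is small.

**Lemma 3.3.** *If $\varepsilon$ is smaller than an absolute constant, then every Gaussian $\gamma$ of variance $\sigma$ satisfies*
$$Q(\gamma)\le C\Big(\langle h^{3/4}\rangle_\gamma^{4/3}+\langle\Lambda_\sigma^\kappa h^{1/2}\rangle_\gamma^2\Big). \tag{3.10}$$

*Proof.* We drop the subscript $\gamma$. When $\varphi$, $Y$ and $b$ are multiplied by the same positive number, both sides of (3.10) are homogeneous of degree $r$. So we may assume
$$\langle h^{3/4}\rangle\le1,\qquad\langle\Lambda_\sigma^\kappa h^{1/2}\rangle\le1, \tag{3.11}$$
and we have to show $Q(\gamma)\le C$. Since $\frac1r<\frac5{4r}\le\frac23$, (3.4) gives $\langle U\rangle\le C$ and $\langle U^{5/4}\rangle\le C$.

For $K\ge1$ put
$$N=\{\Lambda_\sigma\le K^{1/4}\},\qquad S_1=N\cap\{\beta\le\sqrt K\},\qquad S_2=N\cap\{\beta>K\}.$$

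*Step 1. Let $c_1=2^{-13}$. If $K$ exceeds an absolute constant, then*
$$\min\{\gamma(S_1),\gamma(S_2)\}\le2K^{-c_1}. \tag{3.12}$$

Suppose not. Put $L=\log K$ and $F(s)=\gamma(\{x:s(x)<s\})$. Under $\gamma$, the variable $F(s(x))$ is uniformly distributed on $(0,1)$. Hence there are $s_1,s_2$ with $b(s_1)\le\sqrt K$ and $b(s_2)>K$, both satisfying
$$K^{-c_1}\le F(s)\le1-K^{-c_1},\qquad\big(1+n\sigma/R(s)^2\big)^n\le K^{1/4}. \tag{3.13}$$
By monotonicity, (3.13) holds for all $s$ between $s_1$ and $s_2$.

Since $\log b$ is $2$-Lipschitz, $b>\sqrt K$ within distance $L/4$ of $s_2$. So there is an interval $[s_0,s_0+L/4]$ on which $b>\sqrt K$ and (3.13) holds. Let $J=[s_0+L/8,\ s_0+L/4]$. For $s\in J$ we have $R(s)^2\ge e^{L/(4n)}R(s_0)^2$. Using (3.13) at $s_0$, we get
$$\frac{n\sigma}{R(s)^2}\le e^{-L/(4n)}\big(e^{L/(4n)}-1\big)\le\frac L{4n}.$$
Equivalently,
$$\frac{R(s)}{n\sqrt\sigma}\ge\frac2{\sqrt L}\qquad\text{for }s\in J. \tag{3.14}$$

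On the set $\{x:s(x)<s_0\}$ we have $h_3\ge K^{r/2}|J\cap\Theta|$, and this set has $\gamma$-measure at least $K^{-c_1}$. By (3.11),
$$|J\cap\Theta|\le K^{\frac43c_1-\frac r2}\le1.$$

Apply (3.1) with $\mu=\gamma$ and
$$\eta(s)=\frac{1_J(s)}{b(s)\,\mathcal I(F(s))}.$$
From (2.1) and (3.14),
$$\langle\eta(s(x))W\rangle\ge\int_J\frac{w(s)}{b(s)}\,\frac{R(s)}{n\sqrt\sigma}\,ds\ge\frac{|J\setminus\Theta|}{\sqrt L}\ge\frac{L/8-1}{\sqrt L}.$$
On the other hand, $W\le2\beta+U$ and $\eta\le2K^{c_1-1/2}$. So (2.2) gives
$$\langle\eta(s(x))W\rangle\le2\int_{K^{-c_1}}^{1-K^{-c_1}}\frac{dy}{\mathcal I(y)}+2K^{c_1-\frac12}\langle U\rangle\le4\sqrt{2c_1L}+C=\frac{\sqrt L}{16}+C.$$
These two bounds are incompatible for large $L$. This proves (3.12).

*Step 2. Put $A_K=\langle h^{1/2}1_{\{\beta>K\}}\rangle$. There is an absolute $c_2>0$ such that*
$$\min\{\langle U^{5/4}\rangle,A_K\}\le CK^{-c_2}\qquad\text{for all }K\ge1. \tag{3.15}$$

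Both quantities are at most $C$, so we may assume that $K$ is large. Let $\frac12\le\theta\le\frac23$. By (3.11) and Hölder's inequality, every measurable set $S$ satisfies
$$\langle h^\theta1_S\rangle\le\gamma(S)^{1/9}.$$
By (3.11) again, $\langle h^{1/2}1_{N^c}\rangle\le K^{-\kappa/4}$. Interpolating with $\langle h^{3/4}\rangle\le1$ gives
$$\langle h^\theta1_{N^c}\rangle\le K^{-\kappa/12}.$$
Also, by (3.4) and Chebyshev's inequality, $\gamma(\{U>2\sqrt K\})\le CK^{-1/2}$.

The set $\{U>0\}$ is contained in $S_1\cup N^c\cup\{U>2\sqrt K\}$. Taking $\theta=\frac5{4r}$ and $\theta=\frac12$, respectively, we obtain
$$\langle U^{5/4}\rangle\le C\big(\gamma(S_1)^{1/9}+K^{-\kappa/12}+K^{-1/18}\big),\qquad A_K\le\gamma(S_2)^{1/9}+K^{-\kappa/4}.$$
Now (3.15) follows from (3.12).

*Step 3. Conclusion.* By (3.4) and (3.11),
$$\langle|Z|\rangle\le C+C\sum_{j\ge0}2^{j\varepsilon/2}A_{2^j}.$$
Since $\frac45(1-\varepsilon)\ge\frac12$, (3.15) gives $\langle U^{5/4}\rangle^{\frac45(1-\varepsilon)}A_K\le CK^{-c_2/2}$. Hence, for $\varepsilon\le c_2/2$,
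$$Q(\gamma)\le C+C\sum_{j\ge0}2^{j(\varepsilon-c_2)/2}\le C.\qquad∎$$

*Proof of Theorem 1.4.* Doob's inequality in $L^{4/3}$, and Lemma 2.2 with $g=h^{1/2}$, give
$$\mathbb E\sup_{t<T}\Big(\langle h^{3/4}\rangle_{\gamma_t}^{4/3}+\langle\Lambda_{T-t}^\kappa h^{1/2}\rangle_{\gamma_t}^2\Big)\le C\int h\,dx.$$
By Lemmas 3.2 and 3.3, it follows that $|\int G\cdot Z|\le C\varepsilon\int h$. Together with (3.5) and (3.3), this gives
$$\Big|\int W^{-\varepsilon}X\cdot Z\Big|\le C\varepsilon\Big(\mathcal D+\int h_2\Big).$$
Here $\int h_2\le\int|Z|^r<\infty$. Inserting this into (3.2), we obtain
$$\int|Y|^r\ge\int W^r-C\varepsilon\mathcal D+(c-C\varepsilon)\int h_2.$$
If $\varepsilon_0$ is a sufficiently small absolute constant, the right side is at least $\int W^r-\frac12\mathcal D=\mathcal P+\frac12\mathcal D$. ∎

## 4. Proofs of the main theorems

### 4.1. Proof of Theorem 1.1

Let $q_0$ be the conjugate exponent of $2-\varepsilon_0$, and let $r$ be the conjugate exponent of $q$. Assume $f\ne0$, and put
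$$E=\int|\nabla u|^q\,dx,\qquad E^\sharp=\int|\nabla v|^q\,dx.$$

By (1.3), the logarithmic derivative of $|\nabla v|$ with respect to $\log|x|$ lies in $[1-n,1]$. Since $q-1\le2$, the function $b=|\nabla v|^{q-1}$ satisfies (1.6). Note that $b^{r-1}=|\nabla v|$ and $\int b^r=E^\sharp$.

Let $Y=|\nabla u|^{q-2}\nabla u\in L^r$. The Helmholtz decomposition gives $Y=\nabla\varphi+Z$ with $\varphi\in D^{1,r}$, $Z\in L^r$ and $\operatorname{div}Z=0$. The exponent $\frac{nr}{n-r}$ is conjugate to $p$. Therefore
$$E=\int\nabla u\cdot\nabla\varphi=\int f\varphi\le\int f^\sharp\varphi^\sharp=\int|\nabla v|\,|\nabla\varphi^\sharp|. \tag{4.1}$$
This shows that $\mathcal P\ge rE-(r-1)E^\sharp$. Since $\int|Y|^r=E$, Theorem 1.4 gives
$$(r-1)(E^\sharp-E)\ge\tfrac12\mathcal D\ge0,$$
which is (1.4).

Suppose $E=E^\sharp$. Then $\mathcal D=0$, and equality holds in (4.1). The condition $\mathcal D=0$ forces equality in (1.1) and in Young's inequality, so $|\nabla\varphi^\sharp|=b>0$ a.e. By the Brothers–Ziemer theorem, after a translation and a change of sign, $\varphi=\varphi^\sharp$. This function is positive and strictly decreasing. Equality in (4.1) then gives $f=f^\sharp$. The converse is clear.

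Now let $q\ge3+\frac1{n-1}$. In the rest of this proof, constants may depend on $n$ and $q$. Fix $x_0$ with $|x_0|=\frac12$. For $0<\delta<\frac14$, put
$$f=1_{B(0,1)}+\frac1{\omega_n\delta^n}1_{B(x_0,\delta)}.$$
Then $f^\sharp$ is given by the same formula with $x_0$ replaced by $0$. Inside the unit ball, the field generated by $1_{B(0,1)}$ is $-x/n$. Hence
$$\nabla u(x_0+y)=\nabla v(y)-\frac{x_0}n\qquad\text{for }|y|<\tfrac14.$$

The field $\nabla v$ is odd, and $|\nabla v(y)|\ge c|y|^{1-n}$ for $|y|>\delta$. For vectors $\xi,\zeta$ we have
$$\tfrac12\big(|\xi+\zeta|^q+|\xi-\zeta|^q\big)\ge(|\xi|^2+|\zeta|^2)^{q/2}\ge|\xi|^q+\tfrac q2|\xi|^{q-2}|\zeta|^2.$$
It follows that
$$E-E^\sharp\ge c\int_{\delta<|y|<1/4}|y|^{-(n-1)(q-2)}\,dy-\int_{|y|>1/4}|\nabla v|^q\,dy.$$
The last integral is finite and independent of $\delta$. The first tends to infinity as $\delta\to0$, because $(n-1)(q-2)\ge n$. So (1.4) fails for small $\delta$. ∎

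### 4.2. Proof of Theorem 1.2

Put $f=-\Delta u$. Since $1-\frac1n=1-\frac1p+\frac1q$, Theorem 1.1 and (1.3) give
$$\|\nabla u\|_q^q\le\big(n\omega_n^{1/n}\big)^{-q}\int_0^\infty\Big(\int_0^tf^*\Big)^qt^{-1-q(1-1/p)}\,dt. \tag{4.2}$$
Bliss's inequality [2] states that, for $1<p<q$ and $\|f^*\|_p$ fixed, the last integral is maximal exactly when
$$f^*(t)=c\,(1+dt^\alpha)^{-1-1/\alpha},\qquad\alpha=\frac qp-1,\quad c,d>0.$$
Here $\alpha=q/n$. Combine this with the equality statement of Theorem 1.1. The extremals are precisely the multiples, translates and dilates of the function $v$ with
$$\nabla v=x\,(1+|x|^q)^{-n/q},\qquad\Delta v=n\,(1+|x|^q)^{-n/p}.$$
Evaluating two beta integrals, we get
$$\int|\nabla v|^q=\frac{(n-p)\,\omega_n}p\,\frac{\Gamma(\frac np)\Gamma(n-\frac np)}{\Gamma(n)},\qquad\int|\Delta v|^p=n^p\,\frac{n(p-1)}{n-p}\int|\nabla v|^q.$$
Since $\frac1q-\frac1p=-\frac1n$, the ratio $\|\nabla v\|_q/\|\Delta v\|_p$ is the constant in (1.5). ∎

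### 4.3. Proof of Theorem 1.3

Let $k$ be the largest even integer with $k\le m$, and put $g=(-\Delta)^{k/2}u$. Then $g\in L^p$ if $m$ is even, and $g\in D^{1,p}$ if $m$ is odd. Let $I_{k-2}=(-\Delta)^{-(k-2)/2}$ be the Riesz potential, with $I_0$ the identity. By the Hardy–Littlewood–Sobolev inequality, the functions
$$f=-\Delta u=I_{k-2}g,\qquad\tilde f=I_{k-2}g^\sharp$$
belong to $L^{nq/(n+q)}$.

Let $v$ be the radial solution of $-\Delta v=\tilde f$ with $\nabla v\in L^q$. Then $v\in D^{m,p}$ and $(-\Delta)^{k/2}v=g^\sharp$. Hence $\|\nabla^mv\|_p\le\|\nabla^mu\|_p$. This follows from equimeasurability when $m$ is even, and from (1.1) when $m$ is odd.

The function $\tilde f$ is radially nonincreasing. The Riesz inequality gives $\int_A|f|\le\int_B\tilde f$ for every set $A$ of finite measure, where $B$ is the centered ball with $|B|=|A|$. Thus $f^{**}\le\tilde f^{**}$. By Theorem 1.1 and (1.3),
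$$\int|\nabla u|^q\,dx\le\int\Big(\frac{|x|}nf^{**}(\omega_n|x|^n)\Big)^qdx\le\int|\nabla v|^q\,dx.$$
If equality holds, then $f$ is radial about some point by Theorem 1.1, and so is $u$. The assertions on the best constant and the extremals follow. ∎

**Remark.** The proof of Theorem 1.4 uses flatness in two essential ways: the heat flow acts componentwise on vector fields and commutes with the curl, and the heat kernel satisfies (2.1) for all times. We do not know whether Theorem 1.1 holds in $\mathbb H^n$.
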